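\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bS}{\mathbb{S}^2}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eo}{\mathring{\varepsilon}}
\newcommand{\na}{\mathsf{a}}
\newcommand{\nb}{\mathsf{b}}
\newcommand{\np}{\mathsf{p}}
\newcommand{\nr}{\mathsf{r}}
\newcommand{\nee}{\mathsf{e}}
\newcommand{\ngg}{\mathsf{g}}

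\begin{document}

\title{Global stability of accelerating ultrarelativistic shocks for the relativistic Euler equations without symmetry: The full Best--Sari range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a relativistic shock wave running into a cold gas of density $|x|^{-k}$ in three space dimensions. For adiabatic index $\frac43$ and $k>5-\frac{\sqrt3}{2}$, Best and Sari found formal self-similar solutions in which the shock accelerates to the speed of light. We prove that this behavior is realized by exact solutions of the relativistic Euler equations, and that it is globally nonlinearly stable, for every such $k$. The result covers the shell that contains the shock and the sonic surface behind it, and it extends to all adiabatic indices in $(1,2)$. The perturbations are measured with finitely many derivatives. They need not be symmetric, irrotational or isentropic. The flow converges to the self-similar profile, with an amplitude that depends on the direction. The main obstacle is that the shock lies exactly on the boundary of Majda's uniform stability condition. We overcome it by an energy estimate in which the pressure has one more derivative than the velocity and the entropy.
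\end{abstract}

\tableofcontents

\section{Introduction}

An ideal gas in Minkowski space $(\mathbb{R}^{1+3},g)$ obeys the relativistic Euler equations
\begin{align}\label{euler}
\nabla_\mu(nu^\mu)=0,\qquad \nabla_\mu(nh\,u^\mu u^\nu+p\,g^{\mu\nu})=0,\qquad h=1+\frac{1+K}{K}\frac pn .
\end{align}
Here $n$ is the rest mass density, $p$ the pressure, $u$ the unit four-velocity, and $1+K\in(1,2)$ the adiabatic index. The sound speed $c$ is given by $c^2=K(1-h^{-1})$. The usual model of a hot gas has $K=\frac13$. We study solutions with an outgoing shock front $|x|=R(t,\omega)$, $\omega=x/|x|$, ahead of which the gas is cold and at rest:
\begin{align}\label{ambient}
n=|x|^{-k},\qquad p=0,\qquad u=\partial_t .
\end{align}
All five Rankine--Hugoniot conditions of \eqref{euler} are imposed on the front.

\subsection{Self-similar blast waves: First vs second type}

Let $K=\frac13$ and let $\Gamma$ be the Lorentz factor of the shock. To leading order in $\Gamma^{-1}$, the spherically symmetric equations have two families of self-similar solutions.
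\begin{enumerate}
\item First type, $k<4$ (Blandford--McKee \cite{BM}). Conservation of energy forces $\Gamma^2\propto t^{k-3}$.
\item Second type, $k>5-\frac{\sqrt3}{2}$ (Best--Sari \cite{BS}). The shock accelerates so fast that sound from the bulk of the explosion cannot reach it. Smoothness across the resulting sonic surface forces $\Gamma^2\propto t^{(2\sqrt3-3)k+20-12\sqrt3}$.
\end{enumerate}
These solutions are standard tools in the theory of gamma-ray bursts. Neither family solves \eqref{euler} exactly. Sari \cite{Sa} showed that the first family continues, with a hollow interior, up to $k=\frac{17}{4}$, and asked which of the two applies where they overlap.

\subsection{Non-spherical perturbations: Linear predictions}

Gruzinov \cite{Gr} analyzed the linear modes of the Blandford--McKee solution. Wang, Loeb and Waxman \cite{WLW} studied the Best--Sari solution by an approximate mode analysis and by numerical integration of the linearized equations. They found that perturbations of short wavelength may grow, but only by a modest factor. We know of no proof of stability for the Best--Sari solution, at either the linear or the nonlinear level.

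\subsection{Multidimensional shocks: Local theory and global results for potential flow}

Majda \cite{Ma1} proved short time existence of shock fronts that satisfy his uniform stability condition, and M\'etivier \cite{Me} sharpened this theory. For a class of shocks that violate the condition, Coulombel \cite{Co} proved linear estimates with loss of derivatives. The normal mode analysis of relativistic shocks goes back to Kontorovich \cite{Ko}.

The construction of global multidimensional solutions with shocks was posed as a problem in \cite[Section 4.6]{Ma2}. For potential flow, global shocks were obtained by Li, Witt and Yin \cite{LWY}, and by Ginsberg and Rodnianski \cite{GR}, who proved the stability of a decaying pair of weak shocks. Potential flow leaves out the vorticity and entropy that a curved shock generates. For the shocks considered here, whose strength tends to infinity, these cannot be neglected.

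\subsection{Main result: Nonlinear stability in the whole second type range}

\subsubsection{The self-similar profile}

Put $c_0=\sqrt K$ and
\begin{align}\label{param}
\begin{gathered}
\kappa_\pm=\frac{1\mp c_0}{1\pm c_0},\qquad \kappa_s=\frac{1-K}{1+K},\qquad \kappa_+<\kappa_s<1<\kappa_-,\\
a=\frac{c_0}{(1+c_0)^2}\Big(k-\frac{2(1+K)}{1+c_0}\Big),\qquad b=2a-1,\qquad d=\frac{4K}{1-K}-2a,\qquad d_0=\frac{(1-K)a+Kk}{1+K}.
\end{gathered}
\end{align}
We assume throughout that
\begin{align}\label{range}
b\kappa_->(b+d)q\qquad\text{for all }q\in[\kappa_+,\kappa_s].
\end{align}
Since $b+d=\frac{5K-1}{1-K}$ does not depend on $k$, this condition has the form $k>k_*(K)$, and $k_*(\frac13)=5-\frac{\sqrt3}{2}$. Since $b+d>-1$, it implies $b>-1$, that is, $a>0$.

The profile consists of functions of a variable $z\le0$, defined by
\begin{align}\label{profile}
q'=\frac{b\kappa_--(b+d)q}{\kappa_--q},\qquad \widetilde\Theta'=\frac{d}{2(q-\kappa_-)},\qquad \widetilde\Sigma'=\frac{d_0}{1-q},\qquad \xi'=e^{-2\widetilde\Theta},\qquad \widetilde\Pi=-\frac{\widetilde\Theta}{c_0},
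\end{align}
with $q=\kappa_s$ and $\widetilde\Theta=\widetilde\Sigma=\xi=0$ at $z=0$. These equations give $(q\xi')'=b\xi'$, so $q\xi'=b\xi+\kappa_s$. By \eqref{range}, we can fix $z_*>0$ such that
\begin{align}\label{zstar}
q'>0\quad\text{on }[-z_*,0],\qquad q(-z_*)<\kappa_+ .
\end{align}
The sonic point is where $q=\kappa_+$. For $K=\frac13$ this is the Best--Sari profile, and $2q$ is the variable $g\chi$ of \cite{Sa}.

\subsubsection{Coordinates and renormalized variables}

Write $u=\cosh\theta\,\partial_t+\sinh\theta\,\nu\cdot\partial_x$, with $|\nu|=1$. Let $\nu_s(t,\omega)$ be the outward Euclidean unit normal of the front and $V$ its normal speed, so that $\Gamma=(1-V^2)^{-1/2}$. By scaling, the initial time is $t=1$. Given a small $\delta_0>0$, which measures the initial size of $\Gamma^{-1}$, define coordinates $(\tau,z,\omega)$ by
\begin{align}\label{coords}
\tau=\log t,\qquad \delta=\delta_0t^{-a},\qquad r=|x|=R(t,\omega)+2t\delta^2\xi(z).
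\end{align}
The \emph{shell} is the region $(z,\omega)\in\cD=[-z_*,0]\times\bS$. In the shell we set
\begin{align}\label{renorm}
e^\theta=\delta^{-1}e^\Theta,\qquad p=\frac{1+K}{4\delta^2t^k}e^{(1+K)\Pi},\qquad n=\frac{1+K}{2K\delta t^k}e^{\Pi-\Sigma},\qquad \nu=\nu_s+\delta w .
\end{align}
With $\Theta_s=\Theta|_{z=0}$, let
\begin{align*}
U=(\Theta,\Pi,\Sigma,\Theta_s,w,\nu_s-\omega,R/t-1),\qquad \widetilde U=(\widetilde\Theta,\widetilde\Pi,\widetilde\Sigma,0,0,0,0),\qquad \widehat U=U-\widetilde U .
\end{align*}
Multiplying the Lorentz factor of the profile by $e^\Lambda$ produces the family
\begin{align*}
\widetilde U_\Lambda(z)=\widetilde U(z_\Lambda)+\Lambda\Big(1,\frac{2}{1+K},\frac{1-K}{1+K},1,0,0,0\Big),\qquad \xi(z_\Lambda)=e^{2\Lambda}\xi(z).
\end{align*}
Initial data consist of $R(1,\cdot)$ and the state of the gas in the shell at $t=1$. Smooth data are \emph{compatible} if the equations and the jump conditions can be satisfied to infinite order at $t=1$. This is necessary for a piecewise smooth solution with a single front to exist. It restricts only the Taylor series of the data at the front, see Lemma \ref{lem:data}.

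\subsubsection{Main theorem}

\begin{theorem}\label{thm}
Let $K\in(0,1)$ and $k>k_*(K)$. There are constants $N_0\in\mathbb{N}$ and $\varepsilon_0,\lambda_0,C>0$ with the following property. Consider smooth compatible data such that
\begin{align}\label{small}
\eo:=\delta_0+\|\widehat U|_{t=1}\|_{C^{N_0}(\cD)}\le\varepsilon_0 .
\end{align}
Then the shock front problem for \eqref{euler}--\eqref{ambient} has a solution in the shell for all $t\ge1$, with $U$ of class $C^7$ up to the boundary. It is unique in this class. There is a function $\Lambda(\omega)$, with $\|\Lambda\|_{C^7(\bS)}\le C\eo^{1/4}$, such that
\begin{align}\label{conv}
\|U-\widetilde U_{\Lambda(\omega)}\|_{C^7(\cD)}\le C\eo^{1/4}t^{-\lambda_0},\qquad \Gamma(t,\omega)=\frac{e^{\Lambda(\omega)}}{2\delta_0\sqrt{\kappa_s}}\,t^a\big(1+O(t^{-\lambda_0})\big).
\end{align}
If $a>\frac12$, which always holds for $K=\frac13$, then $R-t$ converges uniformly as $t\to\infty$, and
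\begin{align}\label{freeze}
\big|R(t,\omega)-R(1,\omega)-(t-1)\big|\le C\eo^2\qquad\text{for all }t\ge1 .
\end{align}
\end{theorem}
\begin{proof}
Existence and uniqueness are proved in Proposition \ref{prop:global}, using the a priori estimates of Propositions \ref{prop:top} and \ref{prop:low}. The asymptotics are proved in Proposition \ref{prop:asym}.
\end{proof}

\begin{remark}
The inner boundary $z=-z_*$ is spacelike for the acoustic metric, so no condition is imposed there. As with every solution of the second type, the core behind the shell is not expected to be self-similar. We make no claim about the core, or about how an explosion first enters the regime \eqref{small}.
\end{remark}

\begin{remark}
The initial corrugation of the front may have size $\varepsilon_0$, however small $\delta_0$ is. It may thus be far larger than the thickness $\delta_0^2$ of the shell. By \eqref{freeze}, when $a>\frac12$ such a corrugation is frozen in.
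\end{remark}

\begin{remark}
For $K=\frac13$ the theorem includes Sari's overlap range $5-\frac{\sqrt3}{2}<k<\frac{17}{4}$, so the second type solution is a local attractor there too. We do not address the hollow solutions.
\end{remark}

\subsection{Method of proof: Energy estimates at the threshold of uniform stability}

The fluid velocity becomes null as $t\to\infty$. In the variables \eqref{renorm}, sound crosses the sphere at a speed of order $\delta$. At low order we can therefore treat the equations as transport equations and regard angular derivatives as errors. This gives decay, at the cost of derivatives, and a weaker energy estimate at top order pays for the loss. This two-level treatment of a renormalized, asymptotically null fluid was used by Fournodavlos, Marshall and Oliynyk \cite{FMO} for smooth cosmological fluids with extreme tilt. To link the two levels we use the interpolation argument of \cite{FRS}. It requires the energy of order $N$ to grow at a rate independent of $N$. Near the sonic point this follows from $q'>0$, a repulsivity property of the kind used in \cite{MRRS}. The use of Riemann invariants for ultrarelativistic shocks is due to Johnson and McKee \cite{JM}.

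The main work is the top order estimate. As in Blokhin's method \cite{BT}, we derive a wave equation for $P=\frac{\log p}{1+K}$ with a second order boundary condition. Its principal part factors as
\begin{align*}
(M+\sigma_1D)(M+\sigma_2D)P=0,
\end{align*}
where $D$ is timelike and tangent to the shock, and $M$ is the acoustic normal. For a cold ambient gas, $\sigma_1$ vanishes identically. One factor is then a Neumann condition, uniform stability fails, and the energy does not control the highest derivatives of $P$ on the shock. These are the inflow data for the highest derivatives of the vorticity and entropy.

We therefore estimate $P$ with one more derivative than the other unknowns. This is possible because, after differentiation along the flow, the source of the wave equation contains only $P$ at top order. The remaining derivatives are recovered by an elliptic estimate, as in \cite{Li}. The derivative of $P$ along the flow satisfies a boundary condition with three factors. We use one wave energy for each factor, compare \cite{HJ}. The errors in the Neumann factor are converted into interior integrals of Jacobians.

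All these estimates are uniform in a small ambient pressure. This lets us construct the solution as a limit of uniformly stable shocks.

\subsection{Outline of the paper}

Section \ref{sec:setup} derives the equations. Section \ref{sec:boot} defines the energy and the bootstrap assumption. Section \ref{sec:est} contains the estimates and the proof of global existence, and Section \ref{sec:asym} the asymptotics. Appendix \ref{app:RH} solves the jump conditions. Appendix \ref{app:local} treats compatible data and local existence.

\subsection{Notation}

\begin{itemize}
\item $Z$ stands for any of $\partial_\tau,\partial_z,\Omega_1,\Omega_2,\Omega_3$, where the $\Omega_i$ are the rotations of $\bS$ in the coordinates \eqref{coords}. A word $Z^\iota$ is \emph{tangential} if it contains no $\partial_z$.
\item Indices $A,B,I,I'$ range over $\{1,2,3\}$ and are summed when repeated. The superscript $\top$ denotes projection orthogonal to $\omega$.
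\item $\|\cdot\|$ is the norm of $L^2(\cD,dz\,d\omega)$, and $|\cdot|_s$ is the norm of $L^2(\bS)$ at $z=0$.
\item Constants $C$, and those implicit in $O(\cdot)$, depend only on $K,k,z_*$. Any further dependence is shown by a subscript.
\end{itemize}

\section{The equations in the shell and on the shock}\label{sec:setup}

From now on we allow a constant ambient pressure $\eta\ge0$ in \eqref{ambient}. The ambient state is still a static solution. Its density and enthalpy are denoted by $n_0,h_0$, and we put $\varsigma=1-h_0^{-1}$. Since $h_0=1+\frac{1+K}{K}\eta r^k$, this is a smooth function of $\eta t^k$ and $x/t$. We only consider times at which $\eta t^k\le\delta$.

\subsection{The jump conditions}

\begin{lemma}\label{lem:RH}
For large $\theta$ and small $\varsigma\ge0$, the jump conditions of an outgoing compressive shock are equivalent to
\begin{align}\label{RH}
\nu=\nu_s,\quad V=\tanh\psi,\quad \psi=\theta+\operatorname{artanh}\beta,\quad p=\frac{1+K}{4}n_0e^{2\theta}F_1,\quad n=\frac{1+K}{2K}n_0e^\theta F_2 .
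\end{align}
Here $\beta,F_1,F_2$ are smooth functions of $(e^{-\theta},\varsigma)$, equal to $K,1,1$ at the origin. With $c$ evaluated on the state \eqref{RH}, the functions
\begin{align}\label{mu}
\alpha=\frac{\sinh\theta\,\partial_\theta\psi}{\cosh(\psi-\theta)\cosh\psi},\qquad \mu=\frac{\alpha\beta}{c^2-\beta^2}
\end{align}
are also smooth in $(e^{-\theta},\varsigma)$. Moreover, $\mu=1$ if $\varsigma=0$, and $\mu<1$ if $\varsigma>0$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:RH}.
\end{proof}

Through their dependence on $\theta$ and $\varsigma$, we regard $\beta,\alpha,\mu$ as functions on the whole shell.

\subsection{The rescaled frame and the reduced equations}

Let $m=\sinh\theta\,\partial_t+\cosh\theta\,\nu\cdot\partial_x$ and $E_A=\partial_{x^A}-\nu_A\,\nu\cdot\partial_x$. Then $g^{-1}=-u\otimes u+m\otimes m+E_A\otimes E_A$. Our \emph{frame fields} are
\begin{align*}
X_0=\frac{t}{\sinh\theta}u,\qquad X_1=\frac{t}{\sinh\theta}m,\qquad Y_A=\frac{t}{\sinh\theta}E_A .
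\end{align*}
We also use the combinations
\begin{align*}
D=X_0+\beta X_1,\qquad M=X_1+\frac{\beta}{c^2}X_0,\qquad L=X_1-\tanh\theta\,X_0,\qquad X_\pm=\frac{X_0\pm c_0X_1}{1\pm c_0}.
\end{align*}
The fields $L,Y_A$ are tangent to the time slices. By \eqref{RH}, the fields $D,Y_A$ are tangent to the shock. In terms of $P=\frac{\log p}{1+K}$ and the entropy $S=P-\log n$, the system \eqref{euler} reads
\begin{align}\label{frameeq}
\begin{aligned}
X_0P+X_1\theta+\sinh\theta\,Y_A\nu_A&=0,&\qquad X_0\theta+c^2X_1P&=0,\\
\sinh\theta\,X_0\nu_A+c^2Y_AP&=0,& X_0S&=0 .
\end{aligned}
\end{align}

A function of $U$, and possibly of its derivatives, is called \emph{regular} if it is smooth in these variables and in $(z,\omega,\delta,\eta t^k)$ near the profile, up to and including $\delta=\eta=0$. We write $\cO(f)$ for a linear combination of the components of $f$ whose coefficients are regular functions of $(U,ZU)$. The quantities that will tend to zero are collected in
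\begin{align*}
\bd=\big(\delta,\ \eta t^k,\ w,\ \nu_s-\omega,\ \Omega(\nu_s-\omega),\ R/t-1\big).
\end{align*}
Finally, let $\cT=\partial_\tau+tVR^{-1}\nu_s^\top\cdot\nabla_\omega$. This is the $\tau$-derivative along the normal trajectories of the front.

\begin{lemma}\label{lem:reduced}
The coefficients of the frame fields with respect to the fields $Z$ are regular functions of $U$, and
\begin{align}\label{framecoef}
X_{0,1}=\partial_\tau+\frac{b\xi+\kappa_se^{-2\Theta_s}\mp e^{-2\Theta}}{\xi'}\partial_z+\cO(\bd)Z,\qquad Y_A=\cO(\delta,w)Z .
\end{align}
For every frame field $X$, the function $\sinh\theta\,X\nu$ is a regular function of $(U,ZU)$. With $r_\pm=\Theta\pm c_0\Pi$, the equations take the form
\begin{gather}
X_+r_+=\cO(\bd),\qquad X_-r_-=d+\cO(\bd),\qquad X_0\Sigma=-d_0+\cO(\bd),\qquad X_0w=\cO(\delta,w),\label{red}\\
\cT(R\omega/t)=V\nu_s-R\omega/t,\qquad \cT\nu_s=\cO(\delta^2),\qquad V=1+\cO(\delta^2),\label{front}\\
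(1+K)\Pi=2\Theta+\cO(\bd),\qquad \Sigma=\Pi-\Theta+\cO(\bd),\qquad w=0\qquad\text{on }z=0.\label{redbc}
\end{gather}
\end{lemma}
\begin{proof}
The front satisfies $\nabla_\omega R=-R\nu_s^\top/(\nu_s\cdot\omega)$ and $\partial_tR=V/(\nu_s\cdot\omega)$. Differentiating \eqref{coords} along a vector field $X$ gives $X\omega=(Xx)^\top/r$ and
\begin{align*}
\xi'Xz=b\xi\,X\tau+\frac{1}{\nu_s\cdot\omega}\Big\{\frac{\nu_s\cdot Xx-V\,Xt}{2t\delta^2}-\frac{\xi}{r}\,\nu_s^\top\cdot Xx\Big\}.
\end{align*}
For the frame fields, the factor $\delta^{-2}$ cancels because of the identities
\begin{gather*}
\nu_s\cdot\nu=1-\tfrac12\delta^2|w|^2,\qquad \nu_s\cdot E_A=-\delta\,w\cdot E_A,\\
\coth\theta=1+2\delta^2\big(e^{-2\Theta}+\cO(\bd)\big),\qquad V=1-2\delta^2\big(\kappa_se^{-2\Theta_s}+\cO(\bd)\big).
\end{gather*}
This proves \eqref{framecoef}.

A point moving normally with the front has velocity $V\nu_s$. The time derivative of $\nu_s$ along its path is minus the surface gradient of $V$. This proves \eqref{front}.

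Since $\nu_s$ does not depend on $z$,
\begin{align*}
X\nu=(X\tau)\cT\nu_s+\big(X\omega-(X\tau)tVR^{-1}\nu_s^\top\big)\cdot\nabla_\omega\nu_s+\delta\big(Xw-a(X\tau)w\big).
\end{align*}
The vector multiplying $\nabla_\omega\nu_s$ is $\delta\,\cO(\delta,w)$ for $X=X_0,X_1$. It is $tE_A^\top/(r\sinh\theta)$ for $X=Y_A$. Hence $\sinh\theta\,X\nu$ is regular, and
\begin{align*}
\delta^{-1}X_0\nu=X_0w+\cO(\delta,w),\qquad \sinh\theta\,Y_A\nu_A=2+\cO(\bd).
\end{align*}
By \eqref{renorm}, $c^2=K+\cO(\delta)$ and, up to additive constants,
\begin{align*}
\theta=\Theta+a\tau,\qquad P=\Pi+\frac{2a-k}{1+K}\tau,\qquad S=\Sigma+d_0\tau .
\end{align*}
The first line of \eqref{frameeq} gives $X_\pm(\theta\pm c_0P)=\mp\frac{2c_0}{1\pm c_0}+\cO(\bd)$. With the values \eqref{param}, these are the equations for $r_\pm$. The second line gives the equations for $w$ and $\Sigma$. The conditions \eqref{redbc} follow from \eqref{RH}.
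\end{proof}

At $U=\widetilde U$ and $\delta=\eta=0$, the fields become
\begin{align}\label{bgframe}
\begin{gathered}
X_{0,1}=\partial_\tau+(q\mp1)\partial_z,\qquad X_\pm=\partial_\tau+(q-\kappa_\pm)\partial_z,\\
D=(1+K)\big(\partial_\tau+(q-\kappa_s)\partial_z\big),\qquad M=2(\partial_\tau+q\partial_z),\qquad L=2\partial_z,\qquad Y_A=0,
\end{gathered}
\end{align}
and $\widetilde U$ solves \eqref{red}--\eqref{redbc} by \eqref{profile}. Near this state, the equations can be solved for the $\tau$-derivatives. At $z=0$, the equations \eqref{red} can also be solved for the $z$-derivatives.

\subsection{The equations for the higher covariant derivatives}

Call a function \emph{admissible} if it is a smooth function of $(e^{-\theta},\varsigma,c)$ near $(0,0,c_0)$. A \emph{symbol} is a homogeneous polynomial in commuting variables $X_0,X_1,Y_A$ with admissible coefficients. Symbols of degree one, such as $D,M,L$, are \emph{admissible fields}.

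The tensors $\nabla^jP,\nabla^jS,\nabla^ju$ are symmetric in the $j$ derivative slots, because $g$ is flat. They can therefore be evaluated on a symbol $\cC$ of degree $j$. Define the \emph{jets of order $j$} by
\begin{align*}
P[\cC]=\nabla^jP(\cC),\qquad S[\cC]=\nabla^jS(\cC),\qquad \vartheta[\cC]=g(\nabla^ju(\cC),m),\qquad v_A[\cC]=g(\nabla^ju(\cC),E_A).
\end{align*}
In particular, $\vartheta[X]=X\theta$ and $v_A[X]=\sinh\theta\,X\nu_A$. Let
\begin{align*}
J_0=(\Theta,\Pi,\Sigma,\nu,x/t,\delta,\eta t^k).
\end{align*}
Let $J_j$ be the list formed by $J_0$ and the jets of all monomials of degree at most $j$ in the frame fields. Let $\cP$ be the list of fourth order jets of $P$ alone, and put $J=(J_3,\cP)$. For expressions of order $j$, the sign $\equiv$ means equality up to a smooth function of $J_{j-1}$.

For an admissible field $X$, the derivative $XJ_0$ is a smooth function of $J_1$. We have $X\log(t/\sinh\theta)=X\tau-\coth\theta\,\vartheta[X]$ and
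\begin{gather*}
\nabla_Xu=\vartheta[X]m+v_A[X]E_A,\qquad \nabla_Xm=\vartheta[X]u+\coth\theta\,v_A[X]E_A,\\
\nabla_XE_A=v_A[X](u-\coth\theta\,m)-\frac{\nu_A}{\sinh\theta}v_B[X]E_B .
\end{gather*}
So covariant derivatives and commutators of admissible fields are combinations of frame fields, with coefficients smooth in $J_1$. Differentiating $g(u,u)=-1$ shows inductively that $g(\nabla^ju(\cC),u)\equiv0$. It follows that
\begin{align}\label{rule}
X\big(f[\cC]\big)\equiv f[X\cC],\qquad f\in\{P,S,\vartheta,v_A\}.
\end{align}
For $f=P$, the error is a combination of jets of $P$ of order $\deg\cC$, with coefficients smooth in $J_1$. By \eqref{rule}, \emph{a relation $\equiv$ valid in the shell may be multiplied by any symbol, and one valid on the shock by any symbol in $D,Y_A$}.

The equations \eqref{frameeq} are
\begin{align}\label{bulk}
P[X_0]+\vartheta[X_1]+v_A[Y_A]=0,\quad \vartheta[X_0]=-c^2P[X_1],\quad v_A[X_0]=-c^2P[Y_A],\quad S[X_0]=0 .
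\end{align}
Hence every jet whose symbol is divisible by $X_0$ is equivalent to a jet of $P$. Define the wave symbol
\begin{align*}
\Box=D^2-c^2M^2-(c^2-\beta^2)Y_AY_A=\Big(1-\frac{\beta^2}{c^2}\Big)\big(X_0^2-c^2X_1^2-c^2Y_AY_A\big).
\end{align*}

\begin{lemma}\label{lem:systems}
We have $P[\Box]\equiv0$. For every cubic monomial $\cC$, the expressions
\begin{align}\label{S1}
\begin{gathered}
X_0P[\cC]+X_1\vartheta[\cC]+Y_Av_A[\cC],\qquad c^{-2}X_0\vartheta[\cC]+X_1P[\cC],\\
c^{-2}X_0v_A[\cC]+Y_AP[\cC],\qquad X_0S[\cC],\qquad DJ_2
\end{gathered}
\end{align}
are smooth functions of $J_3$. For every quadratic symbol $\cQ$, with $\Phi[X]=P[X_0\cQ X]$, the expressions
\begin{align}\label{S2}
\begin{gathered}
D\Phi[D]-c^2M\Phi[M]-(c^2-\beta^2)Y_A\Phi[Y_A],\\
c^2\big(D\Phi[M]-M\Phi[D]\big),\qquad (c^2-\beta^2)\big(D\Phi[Y_A]-Y_A\Phi[D]\big)
\end{gathered}
\end{align}
are smooth functions of $J$.
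\end{lemma}
\begin{proof}
Multiply the first relation in \eqref{bulk} by $X_0$ and use the next two. This gives $P[\Box]\equiv0$. The claim about \eqref{S1} follows from \eqref{rule} and \eqref{bulk}.

Next, $P[\Box\cQ]$ is a smooth function of $J_3$. Apply $X_0$ to this identity. Since $X_0J_3$ is a smooth function of $J$, so is the fifth order jet $P[X_0\Box\cQ]$. The claim about \eqref{S2} now follows from \eqref{rule} for $f=P$.
\end{proof}

\begin{lemma}\label{lem:shock}
The following hold on the shock.
\begin{enumerate}
\item[(i)] $v_A[Y_B]=v_B[Y_A]$. The jet of any monomial in $X_0,D,Y_A$ is equivalent to a jet of $P$, except possibly for the jets $v_A[Y_{B_1}\cdots Y_{B_j}]$.
\item[(ii)] There are admissible functions $\sigma_1,\sigma_2,\sigma_3\ge0$, with the distinct values $0,\frac{2}{1+K},\frac1K$ at $(0,0,c_0)$, such that the fields $M_i=M+\sigma_iD$ satisfy
\begin{align}\label{bc}
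P[M_1M_2]\equiv0,\qquad P[X_0M_1M_2M_3]\equiv0 .
\end{align}
If $\eta>0$, then $\sigma_1>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On the shock, $v_A[Y_B]$ is $t$ times the second fundamental form of the front in $\mathbb{R}^3$, so it is symmetric. Differentiate \eqref{RH} along $T\in\{D,Y_A\}$. For $v_A[D]$, use the kinematic identity $(\partial_t+V\nu\cdot\partial_x)\nu_A=-E_AV$. We obtain
\begin{align}\label{tang}
P[T]\equiv\alpha_1\vartheta[T],\qquad S[T]\equiv\alpha_2\vartheta[T],\qquad v_A[D]\equiv-\alpha\,\vartheta[Y_A].
\end{align}
Here $\alpha$ is given by \eqref{mu}, the functions $\alpha_1,\alpha_2$ are admissible, and $\alpha_1=\frac{2}{1+K}$ at $(0,0,c_0)$. Monomials containing $X_0$ are handled by \eqref{bulk}. All other monomials are tangential and are handled by \eqref{tang}.

(ii) We have $\beta\vartheta[X_1]=\vartheta[D]-\vartheta[X_0]\equiv\alpha_1^{-1}P[D]+c^2P[X_1]$. The first relation in \eqref{bulk} becomes
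\begin{align*}
c^2P[M]+\alpha_1^{-1}P[D]+\beta v_A[Y_A]\equiv0 .
\end{align*}
Multiply by $\alpha_1D$ and use \eqref{tang} to get $P[\alpha_1c^2MD+D^2-\alpha\beta Y_AY_A]\equiv0$. Eliminating $Y_AY_A$ with $P[\Box]\equiv0$ gives
\begin{align*}
P\big[\mu c^2M^2+\alpha_1c^2MD+(1-\mu)D^2\big]\equiv0 .
\end{align*}
This is the first relation in \eqref{bc}, with $\sigma_1+\sigma_2=\alpha_1/\mu$ and $\sigma_1\sigma_2=(1-\mu)/(\mu c^2)$. The two roots are distinct at $(0,0,c_0)$, hence real and smooth nearby. The sign of $\sigma_1$ comes from Lemma \ref{lem:RH}.

Put $\sigma_3=\beta^{-1}$. Since $D-\beta M=(1-\beta^2c^{-2})X_0$, the symbol $X_0M_3$ is a multiple of $D^2-\beta^2M^2$. Modulo $\Box$, this is a symbol in $D,Y_A$. We may therefore multiply the first relation in \eqref{bc} by it, which gives the second.
\end{proof}

The coefficients of the frame fields also involve $W=(w,\Theta-\Theta_s)$. Indeed, $U$ is a smooth function of $(z,J_0,W)$. From
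\begin{align*}
\partial_z=2t\delta^2\xi'\,\omega\cdot\partial_x=2\delta^2\xi'\sinh\theta\,\big((\omega\cdot\nu)\cosh\theta\,L+\omega_AY_A\big)
\end{align*}
and $\partial_zW=(\delta^{-1}\partial_z\nu,\partial_z\theta)$, we see that
\begin{align}\label{Weq}
\partial_zW\ \text{is a smooth function of }(z,J_1),\qquad W|_{z=0}=0 .
\end{align}

\section{The energy and the bootstrap assumption}\label{sec:boot}

\subsection{The top order energy}

Let $N\ge7$ and $N_0=2N+8$. The weight $\chi=z+z_*$ vanishes on the inner boundary. Summing over words of length $N$, define
\begin{align*}
\cE_{tan}(\tau)&=\sum_{\iota\text{ tangential}}\big\{\|Z^\iota(J_3,W)\|^2+\|\chi Z^\iota\cP\|^2+|Z^\iota J_3|_s^2\big\},\\
\cE(\tau)&=\cE_{tan}(\tau)+\sum_{\iota\text{ not tangential}}\big\{\|Z^\iota(J_3,W)\|^2+\|\chi Z^\iota\cP\|^2\big\}.
\end{align*}
The profile is not subtracted, so these energies are not small.

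\subsection{Bootstrap assumption}

We consider a smooth solution on $[0,\tau_1]\times\cD$, with data satisfying \eqref{small}, such that
\begin{align}\label{boot}
\|\widehat U\|_{C^7([0,\tau_1]\times\cD)}\le\varepsilon,\qquad \eta t^k\le\delta\le\varepsilon .
\end{align}
The constants will be chosen in the order $N$, $\varepsilon$, $\varepsilon_0$.

Solving the reduced equations for the time derivatives shows that $|Z^\iota\widehat U|\le C_N\eo$ at $\tau=0$ for $|\iota|\le N_0$. Extend $U$ to $\tau\in[-1,0]$ by its Taylor polynomial in $\tau$ of degree $N+4$. On that interval $\|\widehat U\|_{C^{N+4}}\le C_N\eo$. The extension serves only to make the unit slabs $Q_s=[s-1,s]\times\cD$ available for all $s\in[0,\tau_1]$.

By Lemma \ref{lem:reduced} and \eqref{rule}, jets of order $j$ are regular functions of $U,\dots,Z^jU$. We use the same formulas for $\tau<0$. Thus $\cE\le C_N$ for $\tau\le0$, and
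\begin{align}\label{C3}
\|(J,W)\|_{C^3([-1,\tau_1]\times\cD)}\le C .
\end{align}
In the $C^1$ norm, admissible functions are within $C\varepsilon$ of constants, and the frame fields are within $C\varepsilon$ of \eqref{bgframe}.

\section{Global stability estimates}\label{sec:est}

\subsection{Commutation rules and remainders}

Fix $z_1\in(0,z_*)$ with $q(-z_1)>\kappa_+$, and call $\{z\ge-z_1\}$ the \emph{collar}. Fix a word $Z^\iota$ of length $N$ that contains $\partial_z$ exactly $j$ times. If $j=0$, let $\zeta=1$. If $j\ge1$, let $\zeta(z)$ be a fixed cutoff, equal to $1$ outside the collar and to $0$ near the shock. Write
\begin{align*}
\dot f=\zeta Z^\iota f,\qquad \dot P[\cC]=\zeta Z^\iota\big(P[\cC]\big),\quad\text{and so on.}
\end{align*}
Let $F$ be a smooth function of $z$ and of a sublist $J'$ of $(J,W)$, let $f$ be a smooth function of $J$, and let $X$ be admissible. Then
\begin{align}
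\dot F&=O(|\dot J'|)+\text{rem},\qquad (Ff)^{\boldsymbol\cdot}=F\dot f+O(|\dot J'|)+\text{rem},\label{V1}\\
(Xf)^{\boldsymbol\cdot}&=X\dot f+jq'(X\tau)\dot f+O(|\dot J_0|+|\dot W|)+\text{rem}.\label{V2}
\end{align}
The implicit constants do not depend on $N$. The remainders are bounded by sums of terms of three types:
\begin{enumerate}
\item[(I)] $C_N\prod_l|Z^{\iota_l}(J,W)|$, with all $|\iota_l|\le N-1$ and $\sum_l|\iota_l|\le N+1$;
\item[(II)] $C_N\varepsilon|Z^{\iota'}J|$, with $|\iota'|=N$;
\item[(III)] $C|Z^\iota(J,W)|$, restricted to the collar.
\end{enumerate}
Types (II) and (III) occur only in \eqref{V2}, and type (III) only for $j\ge1$. A remainder contains $\cP$ only if $F$ or $f$ does.

These rules are the chain and Leibniz rules, together with \eqref{C3} and one further fact. For the fields \eqref{bgframe}, $[\partial_z,X]=q'(X\tau)\partial_z$ and $[\partial_\tau,X]=[\Omega_i,X]=0$. The true commutators differ from these by $O(\varepsilon)Z$, which produces type (II). Type (III) comes from $X\zeta$. If $j=0$ and $X$ is tangent to the shock, the rules hold on the shock with tangential derivatives only.

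Let $\nr(\tau)$ be the sum of the following norms:
\begin{itemize}
\item $\|\cdot\|$ of all remainders that do not contain $\cP$;
\item $\|\chi\,\cdot\|$ of all remainders that contain $\cP$;
\item if $j=0$, also $|\cdot|_s$ of all tangential remainders, except those of type (II) that contain $\cP$.
\end{itemize}
The excepted terms will never occur.

\begin{lemma}\label{lem:rem}
For every $\lambda>0$,
\begin{align*}
\int_0^{\tau_1}e^{-2\lambda\tau}\nr^2\,d\tau\le C_{N,\lambda}\int_0^{\tau_1}e^{-2\lambda\tau}\big(\varepsilon^2\cE+j\,\cE_{tan}\big)d\tau+C_{N,\lambda,\varepsilon}.
\end{align*}
\end{lemma}
\begin{proof}
It suffices to prove the unweighted bound on each slab $Q=Q_s$, and to sum over $s=\tau_1,\tau_1-1,\dots$. Type (II) is immediate.

\emph{Type (I).} Put $\mathcal{J}=(J_3,W,\chi\cP)$. By \eqref{rule}, $\cP$ is a smooth function of $(z,W,J_3,ZJ_3)$. Moser's inequality gives
\begin{align*}
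\|\cP\|_{H^l(Q)}\le C_N\big(1+\|(J_3,W)\|_{H^{l+1}(Q)}\big),\qquad l\le N-1 .
\end{align*}
In particular, $\|\mathcal{J}\|_{H^N(Q)}^2\le C_N(1+\int_{s-1}^s\cE)$.

If one factor of a product of type (I) has $N-1$ derivatives, the other factors are bounded by \eqref{C3}. Otherwise $\sum_l(|\iota_l|-3)_+\le N-5$. In that case the Gagliardo--Nirenberg inequality, applied to $Z^3(J,W)$, bounds the $L^2$ norm of the product by $C_N(1+\|(J,W)\|_{H^{N-2}(Q)})$. The same argument applies on the shock. So the total contribution of type (I) to $\|\nr\|_{L^2(s-1,s)}$ is at most
\begin{align*}
C_N\big(1+\|\mathcal{J}\|_{H^{N-1}(Q)}+\|\mathcal{J}\|_{H^{N-1}(Q\cap\{z=0\})}\big)\le\varepsilon\|\mathcal{J}\|_{H^N(Q)}+C_{N,\varepsilon}.
\end{align*}
The last step uses the trace theorem and interpolation with \eqref{C3}.

\emph{Type (III).} In the collar, $X_0z$ and $X_\pm z$ are bounded away from zero. We claim that there $\partial_z(J,W)$ is an affine function of the tangential first derivatives of $J$, with coefficients smooth in $(z,J,W)$. For $J_2$ and $W$, this follows from \eqref{rule}, the formula for $\partial_z$, and \eqref{Weq}. For the third order jets, it follows from \eqref{S1}.

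For $\cP$, first take the coefficients \eqref{bgframe}. Since $D\pm c_0M=(1\pm c_0)^2X_\pm$, the first two equations in \eqref{S2} determine $\partial_z\Phi[X_0]$ and $\partial_z\Phi[X_1]$ for every $\cQ$. Also, $X_0P[X\cC]-XP[X_0\cC]$ is a smooth function of $J$ for every cubic $\cC$. Using this twice determines first $\partial_z\Phi[Y_A]$, and then all of $\partial_z\cP$. Thus the matrix multiplying $\partial_z\cP$ in these equations has a left inverse. This persists for small $\varepsilon$, which proves the claim.

Using the claim $j$ times, we bound $|Z^\iota(J,W)|$ in the collar by $C_N$ times the tangential derivatives of order $N$, plus terms of type (I). Since $\chi$ is bounded below in the collar, the lemma follows.
\end{proof}

\subsection{Trace and elliptic estimates}

Let $\cQ_i=\prod_{l\ne i}M_l$ and $\Phi_i[X]=P[X_0\cQ_iX]$ for $i=1,2,3$. For the fixed word $\iota$, set
\begin{gather*}
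\na=\|(\dot J_3,\dot W)\|,\qquad \nb=|\dot J_3|_s,\qquad \np=\|\chi\dot\cP\|,\qquad \nee=\sum_{i}\ \sum_{X\in\{D,M_i,Y_A\}}\|\chi\dot\Phi_i[X]\|,\\
\ngg=(\na+\nr)(\na+\np+\nr).
\end{gather*}
Since the $\sigma_i$ are distinct, the $\cQ_i$ span the quadratic symbols in $X_0,X_1$. For every such symbol $\cQ$ and every admissible $X$, \eqref{V1} gives
\begin{align}\label{econtrol}
\|\chi\dot P[X_0\cQ X]\|\le C(\nee+\na+\nr).
\end{align}

\begin{lemma}\label{lem:ell}
At each time, $\nb^2\le C\ngg$ and $\np^2\le C(\nee^2+\ngg)$.
\end{lemma}
\begin{proof}
Only the fields $L,Y_A$ are used as derivatives here, so the term with $j$ in \eqref{V2} is absent. Their divergences are bounded. Their commutators are tangent to the slices, so they are bounded combinations of $L,Y_A$. On the shock, $[Y_A,Y_B]$ is a bounded combination of the $Y_I$ alone. We use the identity
\begin{align}\label{jac}
Xf\,X'f'-X'f\,Xf'=X(fX'f')-X'(fXf')-f[X,X']f'.
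\end{align}

\emph{Step 1. The trace estimate.} We may assume $j=0$. Integrating the divergence of $\chi f^2L$ gives $|f|_s^2\le C\|f\|(\|f\|+\|\chi Lf\|)$. Hence $|f|_s^2\le C\ngg$ when $f$ is a component of $\dot J_2$, or $f=\dot P[\cC]$ with $\cC$ cubic. By Lemma \ref{lem:shock}(i), it remains to treat $\dot v_A[Y_BY_IY_{I'}]$.

Fix $I,I'$ and put $f_A=\dot v_A[Y_IY_{I'}]$. Up to errors whose squared norm on the shock is at most $C\ngg$,
\begin{align*}
\dot v_A[Y_BY_IY_{I'}]=Y_Bf_A=Y_Af_B,\qquad Y_Af_A=-\dot P[X_0Y_IY_{I'}]-\dot\vartheta[X_1Y_IY_{I'}].
\end{align*}
Here we used the symmetry of $v_A[Y_B]$ and \eqref{bulk}. The last two jets have already been estimated. Integrating \eqref{jac} over $\bS$ gives
\begin{align*}
\int_{\bS}Y_Bf_A\,Y_Af_B\,d\omega\le|Y_Af_A|_s^2+C|f|_s|Yf|_s .
\end{align*}
Since $|f|_s^2\le C\ngg$, it follows that $|Yf|_s^2\le C\ngg$. Hence $\nb^2\le C\ngg$.

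\emph{Step 2. Removing pairs of angular derivatives.} Write $\langle f,f'\rangle=\int_\cD\chi^2ff'$. For $X,X'\in\{L,Y_A\}$ and cubic symbols $\cC,\cC'$, apply \eqref{jac} to $f=\dot P[\cC]$ and $f'=\dot P[\cC']$. With \eqref{rule} and \eqref{V2}, this gives
\begin{align}\label{exchange}
\langle\dot P[\cC X],\dot P[\cC'X']\rangle=\langle\dot P[\cC X'],\dot P[\cC'X]\rangle+\int_{z=0}\chi^2f\big((Xz)X'f'-(X'z)Xf'\big)d\omega+O(\ngg).
\end{align}
Take $X=Y_A$, $X'=Y_B$, $\cC=\cQ Y_B$ and $\cC'=\cQ Y_A$, with $\cQ$ quadratic. There is no boundary term, and
\begin{align*}
\sum_{A,B}\|\chi\dot P[\cQ Y_AY_B]\|^2=\|\chi\dot P[\cQ Y_AY_A]\|^2+O(\ngg).
\end{align*}
By $P[\Box]\equiv0$, we can replace $Y_AY_A$ by $c^{-2}X_0^2-X_1^2$. After at most two such steps, only monomials with at most one $Y_A$ remain. Those containing $X_0$ are controlled by \eqref{econtrol}. This leaves $X_1^4$ and $X_1^3Y_A$.

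\emph{Step 3. The normal derivatives.} Let $\cB=M_1M_2$. Modulo $X_0$, we have $\cB=(1+\sigma_1\beta)(1+\sigma_2\beta)X_1^2$ and $L=X_1$. It therefore suffices to estimate $\dot P[\cB L^2]$ and $\dot P[\cB LY_A]$.

Use \eqref{exchange} with $X=Y_A$, $X'=L$, $\cC=\cB L$ and $\cC'=\cB Y_A$. On the shock, $P[\cB Y_AY_A]$ is a smooth function of $J_3$, by \eqref{bc}. Thus $|Y_A\dot P[\cB Y_A]|_s\le C(\nb+\nr)$, and the boundary term is $O(\ngg)$ by Step 1. We obtain
\begin{align*}
\sum_A\|\chi\dot P[\cB LY_A]\|^2=\langle\dot P[\cB L^2],\dot P[\cB Y_AY_A]\rangle+O(\ngg).
\end{align*}
Modulo $\Box$, we have $Y_AY_A=-L^2+X_0X$ for an admissible $X$. By \eqref{econtrol} and Young's inequality,
\begin{align*}
\|\chi\dot P[\cB L^2]\|^2+\sum_A\|\chi\dot P[\cB LY_A]\|^2\le C(\nee^2+\ngg).
\end{align*}
Together with Step 2, this proves the bound on $\np$.
\end{proof}

\subsection{Top order energy estimates}

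Put
\begin{align*}
\mathsf{E}=\na^2+\nb^2+\np^2,\qquad \mathsf{I}(\tau)=(\mathsf{E}+\nr^2)(0)+\int_0^\tau(\mathsf{E}+\nr^2)\,d\tau'.
\end{align*}

\begin{lemma}\label{lem:energy}
There is a constant $\lambda>0$, independent of $N$, such that $\mathsf{E}\le\lambda(\nr^2+\mathsf{I})$ on $[0,\tau_1]$.
\end{lemma}
\begin{proof}
\emph{Step 1. The basic inequality.} Both \eqref{S1} and \eqref{S2} have the form $\cA f=F$, where $\cA$ is a symmetric matrix of admissible fields. By \eqref{bgframe} and $c_0<1$, the matrix $\cA\tau$ is positive definite. The eigenvalues of $(\cA\tau)^{-1}\cA z$ are close to values among $q-\kappa_\pm$, $q-1$ and $q-\kappa_s$. By \eqref{zstar}, $\cA z$ is negative definite near $z=-z_*$.

Apply \eqref{V2} to each entry of $\cA$, multiply by $\varpi^2\dot f$ with $\varpi=1$ or $\varpi=\chi$, and integrate over $\cD$. The term $jq'\dot f\cdot(\cA\tau)\dot f$ is nonnegative and can be dropped. So can the flux through the inner boundary. The term $\varpi\varpi'\dot f\cdot(\cA z)\dot f$ has a favorable sign near that boundary, and is $O(\varpi^2|\dot f|^2)$ elsewhere. Hence
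\begin{align}\label{basic}
\frac{d}{d\tau}\int_\cD\varpi^2\dot f\cdot(\cA\tau)\dot f\le-\int_{z=0}\varpi^2\dot f\cdot(\cA z)\dot f\,d\omega+C(\mathsf{E}+\nr^2).
\end{align}
We use $\varpi=1$ for \eqref{S1} and $\varpi=\chi$ for \eqref{S2}.

\emph{Step 2. The jets of order at most three.} For \eqref{S1}, the boundary term in \eqref{basic} is $O(\nb^2)$. So $\|\dot J_3\|^2\le C\mathsf{I}$. If $j=0$, integrating \eqref{Weq} in $z$ gives $\|\dot W\|\le C(\|\dot J_1\|+\nr)$. If $j\ge1$, then \eqref{Weq} shows that $\dot W$ is a remainder of type (I). Thus
\begin{align}\label{aest}
\na^2\le C(\nr^2+\mathsf{I}).
\end{align}

\emph{Step 3. The three wave energies.} We claim that
\begin{align}\label{eest}
\nee^2\le C(\ngg+\mathsf{I}).
\end{align}
In \eqref{S2} with $\cQ=\cQ_i$, take $\Phi_i[D],\Phi_i[M_i],\Phi_i[Y_A]$ as unknowns. Multiply the system by the transpose of this change of variables, so that it keeps the form of Step 1. For $j\ge1$ there is no boundary term, and \eqref{eest} follows.

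Let $j=0$. On the shock, $Dz=Y_Az=0$ and $Mz>0$. The boundary term in \eqref{basic} is
\begin{align*}
\int_{z=0}F_0\,\dot\Phi_i[D]\big(\dot\Phi_i[M_i]-\sigma_i\dot\Phi_i[D]\big)d\omega,\qquad F_0=2z_*^2c^2Mz>0 .
\end{align*}
Since $\sigma_i\ge0$, we drop the second term. By \eqref{bc}, $\Phi_i[M_i]=G$ on the shock, where $G$ is a smooth function of $J_3$. With $f=\dot P[X_0\cQ_i]$, we have $|\dot\Phi_i[D]-Df|_s\le C(\nb+\nr)$. Integrate by parts along the shock and use $\nb^2\le C\ngg$:
\begin{align*}
\int_0^\tau\!\!\int_{z=0}F_0\,\dot\Phi_i[D]\,\dot G=-\int_0^\tau\!\!\int_{z=0}F_0\,f\,D\dot G+O(\ngg+\mathsf{I}).
\end{align*}

The fourth order jets in $DG$ have symbols divisible by $D$. By Lemma \ref{lem:shock}(i), they are equivalent on the shock to jets of $P$. Modulo $\Box$, every quartic symbol is a sum of symbols $T\cC$ with $T\in\{D,Y_A\}$. So on the shock $DG=\sum F\,P[T\cC]+F'$, with $F,F'$ smooth in $J_3$. By \eqref{rule}, \eqref{V1} and \eqref{V2},
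\begin{align*}
\Big|D\dot G-\sum F\,T\dot P[\cC]\Big|_s\le C(\nb+\nr).
\end{align*}

It remains to bound integrals $\int_0^\tau\int_{z=0}Ff\,Tf'$, where $f'=\dot P[\cC]$ is of third order and $F$ is bounded in $C^1$ on the shell. By the divergence theorem,
\begin{align*}
\int_{z=0}Ff\,Tf'\,d\omega=\int_\cD\operatorname{div}\Big(\frac{\chi^2F}{z_*^2\,Lz}\,f\,(Tf')\,L\Big).
\end{align*}
All terms on the right are $O(\mathsf{E}+\nr^2)$, except the one with $LTf'$. In that term write $LT=TL+[L,T]$, and integrate $T$ by parts over $[0,\tau]\times\cD$. There are no lateral boundary terms, because $T$ is tangent to the shock and $\chi$ vanishes on the inner boundary. The resulting spacetime integrals, and the term at time $0$, are $O(\mathsf{I})$. The term at time $\tau$ is at most $C\|f\|\|\chi Lf'\|\le C\ngg$. This proves \eqref{eest}.

\emph{Step 4. Conclusion.} Lemma \ref{lem:ell} and \eqref{eest} give $\nb^2+\np^2\le C(\ngg+\mathsf{I})$. Absorb the factor $\np$ in $\ngg$ by Young's inequality, and then use \eqref{aest}. Every constant depending on $N$ has been placed in $\nr$.
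\end{proof}

\begin{proposition}\label{prop:top}
For each $N\ge7$ there is $\varepsilon=\varepsilon(N)>0$ such that \eqref{boot} implies
\begin{align}\label{top}
\|U\|_{H^N(Q_s)}\le C_Ne^{\lambda s},\qquad s\in[0,\tau_1].
\end{align}
The constants do not depend on $\tau_1$, $\delta_0$ or $\eta$.
\end{proposition}
\begin{proof}
Write $[\![f]\!]=\int_0^{\tau_1}e^{-2\lambda\tau}f\,d\tau$. For $f\ge0$ we have $[\![\int_0^\tau f]\!]\le\frac{1}{2\lambda}[\![f]\!]$. So Lemma \ref{lem:energy} gives $[\![\mathsf{E}]\!]\le C[\![\nr^2]\!]+C_N$.

Sum first over tangential words and then over all words, using Lemma \ref{lem:rem}. The part of $\cE$ removed by $\zeta$ is a remainder of type (III). We find
\begin{align*}
[\![\cE_{tan}]\!]\le C_N\varepsilon^2[\![\cE]\!]+C_{N,\varepsilon},\qquad [\![\cE]\!]\le C_N[\![\cE_{tan}]\!]+C_N\varepsilon^2[\![\cE]\!]+C_{N,\varepsilon}.
\end{align*}
Fixing $\varepsilon$ small in terms of $N$ gives $[\![\cE]\!]\le C_N$. Since $U$ is a smooth function of $(z,J_0,W)$, this implies \eqref{top}.
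\end{proof}

\subsection{Low order decay estimates}

We now fix
\begin{align*}
\lambda_1=\tfrac12\min\big\{1,\,a,\,\min_{[-z_*,0]}q'\big\},\qquad \lambda_0=\tfrac14\lambda_1,\qquad N\ge\max\{21+40\lambda/\lambda_1,\ s_0+3\},
\end{align*}
where $s_0$ is the integer in Theorem \ref{thm:MM}, and we take $\varepsilon=\varepsilon(N)$.

Let $f$ be a component of $U$ or $\partial_\tau U$, and let $\lambda'\ge\lambda_1/2$ and $\varepsilon'\le1$. Then
\begin{align}\label{interp}
|f|\le C_N\varepsilon'e^{-\lambda'\tau}\ \text{ on }[-1,\tau_1]\times\cD\qquad\Longrightarrow\qquad \|f\|_{C^7(Q_s)}\le C_N(\varepsilon')^{1/2}e^{-\lambda's/2}.
\end{align}
To see this, use $H^{10}\subset C^7$ in four dimensions, and interpolate $H^{10}$ between $L^2$ and $H^{N-1}$. The claim follows from \eqref{top}, because $\frac{10}{N-1}(\lambda+\lambda')\le\frac12\lambda'$.

\begin{proposition}\label{prop:low}
Under \eqref{boot}, for all $s\in[0,\tau_1]$,
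\begin{align}\label{low}
\|(w,\nu_s-\omega,R/t-1)\|_{C^7(Q_s)}+\|\partial_\tau(\Theta,\Pi,\Sigma)\|_{C^7(Q_s)}\le C_N\eo^{1/4}e^{-\lambda_0s}.
\end{align}
Consequently, $\|\widehat U\|_{C^7([0,\tau_1]\times\cD)}\le C_N\eo^{1/4}$.
\end{proposition}
\begin{proof}
By \eqref{bgframe}, $X_0z$ and $X_-z$ are negative and bounded away from zero. Their backward integral curves therefore reach the shock or the initial slice within a bounded $\tau$-interval. On the other hand, $X_+z$ is positive on the shock and negative on the inner boundary. So backward integral curves of $X_+$ stay in the shell until $\tau=0$.

\emph{Step 1. The front and the transverse velocity.} We have $|X_0w|\le C(|w|+\delta)$, and $w=0$ on the shock. Gr\"onwall's inequality on a bounded interval gives $|w|\le C\eo e^{-a\tau}$. By \eqref{front}, the vector $f=R\omega/t-\nu_s$ satisfies $\cT f=-f+O(\delta^2)$. Hence $|f|\le C\eo e^{-\lambda_1\tau}$. Since $\omega$ and $\nu_s$ are unit vectors, this bounds $R/t-1$ and $\nu_s-\omega$. Now \eqref{interp} gives the first part of \eqref{low}, and also
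\begin{align*}
|\bd|+|Z\bd|\le C_N\rho,\qquad \rho(\tau):=\eo^{1/2}e^{-\lambda_1\tau/2}.
\end{align*}

\emph{Step 2. The outgoing Riemann invariant.} Differentiate its equation in $z$. By \eqref{framecoef} and \eqref{boot},
\begin{align*}
\big|X_+\partial_zr_++(q'+O(\varepsilon))\partial_zr_+\big|\le C_N\rho .
\end{align*}
Since $q'\ge2\lambda_1$ and $X_+\tau=1+O(\varepsilon)$, integration along $X_+$ gives $|\partial_zr_+|\le C_N\rho$. The equation for $r_+$ then gives $|\partial_\tau r_+|\le C_N\rho$.

\emph{Step 3. The incoming variables.} By \eqref{redbc}, $r_\pm=\frac{(1\pm c_0)^2}{1+K}\Theta_s+\cO(\bd)$ on the shock. So $\partial_\tau\Theta_s$ and the traces of $\partial_\tau r_-$ and $\partial_\tau\Sigma$ are bounded by $C_N\rho$. Differentiate \eqref{red} in $\tau$, and use \eqref{framecoef} and $2\Theta=r_++r_-$:
\begin{align*}
|X_-\partial_\tau r_-|+|X_0\partial_\tau\Sigma|\le C|\partial_\tau r_-|+C_N\rho .
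\end{align*}
Integrating over bounded intervals, first along $X_-$ and then along $X_0$, gives $|\partial_\tau(\Theta,\Pi,\Sigma)|\le C_N\rho$. A second use of \eqref{interp} proves \eqref{low}. The last claim follows by integration in $\tau$.
\end{proof}

\subsection{Existence and uniqueness for all $t\ge1$}

\begin{lemma}\label{lem:unique}
Two $C^7$ solutions in the shell that satisfy \eqref{boot}, with the same $\eta\ge0$ and the same data at some time, agree at all later times.
\end{lemma}
\begin{proof}
Let $\dot f$ now denote the difference between the values of $f$ for the two solutions at the same point $(\tau,z,\omega)$. Use the vector fields of the first solution. By the mean value theorem, \eqref{V1} and \eqref{V2} hold with $j=0$ and no remainder. The operation also commutes with $\partial_z$ and with restriction to the shock. The proofs of Lemmas \ref{lem:ell} and \ref{lem:energy} use nothing else about $\dot f$. The data determine the initial jets, so $\mathsf{E}\le\lambda\int\mathsf{E}$. Hence $\mathsf{E}=0$.
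\end{proof}

\begin{proposition}\label{prop:global}
For small $\varepsilon_0$, the data in Theorem \ref{thm} have a unique global $C^7$ solution in the shell. It satisfies the bounds of Proposition \ref{prop:low} and its proof for all $\tau\ge0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:data}, there are compatible data for each small ambient pressure $\eta>0$, which converge smoothly to the given data as $\eta\to0$. Let $\tau_\eta$ be the time at which $\eta t^k=\delta$. Then $\tau_\eta\to\infty$ as $\eta\to0$.

Fix $\eta>0$. Extend the data smoothly into the ball enclosed by the shell, with $n,p>0$. Make the ambient density constant outside a ball that the shock cannot reach before $\tau_\eta$. Theorem \ref{thm:MM} and Lemma \ref{lem:UKL} give a local solution, smooth on each side of the front. The ambient gas is undisturbed, because the front is supersonic relative to it. Restrict the solution to the shell.

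As long as \eqref{boot} holds, Proposition \ref{prop:low} improves the bound on $\widehat U$ to $\varepsilon/2$, provided $\varepsilon_0$ is small. By \eqref{top}, the $C^{s_0}$ norms stay bounded for $\tau\le\tau_\eta$. By Lemma \ref{lem:UKL}, the shock stays in a compact set of uniformly stable shocks. At any such time we can therefore extend the state into the ball again, with bounded $C^{s_0}$ norm, and apply Theorem \ref{thm:MM} with a uniform time step. The pieces agree in the shell by Lemma \ref{lem:unique}. So the solution exists, and satisfies \eqref{boot}, on $[0,\tau_\eta]$.

The bounds \eqref{top} and \eqref{low} do not depend on $\eta$. As $\eta\to0$, a subsequence converges in $C^7$ on compact time intervals. The limit is a global solution with $\eta=0$ and with the same bounds. Uniqueness follows from Lemma \ref{lem:unique} and a continuity argument.
\end{proof}

\section{Asymptotics of the flow and of the front}\label{sec:asym}

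\begin{proposition}\label{prop:asym}
The solution of Proposition \ref{prop:global} has the asymptotic behavior stated in Theorem \ref{thm}.
\end{proposition}
\begin{proof}
By \eqref{low}, $U$ converges in $C^7(\cD)$ as $t\to\infty$, with error at most $C\eo^{1/4}t^{-\lambda_0}$, and $\bd\to0$. Let $\Lambda(\omega)$ be the limit of $\Theta_s$. In the limit $\partial_zr_+=0$. In the variable $\xi$, the equations \eqref{red} and \eqref{redbc} become
\begin{gather*}
2\big(b\xi+\kappa_se^{-2\Lambda}-\kappa_-e^{-2\Theta}\big)\partial_\xi\Theta=d,\qquad \big(b\xi+\kappa_se^{-2\Lambda}-e^{-2\Theta}\big)\partial_\xi\Sigma=-d_0,\\
(\Theta,\Pi,\Sigma)|_{\xi=0}=\Lambda\Big(1,\frac{2}{1+K},\frac{1-K}{1+K}\Big).
\end{gather*}
For each $\omega$ this is a regular initial value problem, and $\widetilde U_{\Lambda(\omega)}$ solves it. This proves the first part of \eqref{conv}. The second part follows from $\Gamma=\cosh\psi$ and \eqref{RH}.

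Let $a>\frac12$. By \eqref{front}, $\cT(R\omega-t\nu_s)=O(t\delta^2)$, which is integrable in $\tau$. Hence $|R\omega-t\nu_s|\le C\eo$, and so $|\nu_s-\omega|\le C\eo/t$. It follows that
\begin{align*}
\partial_tR=\frac{V}{\nu_s\cdot\omega}=1+O\big(\eo^2t^{-2a}+\eo^2t^{-2}\big).
\end{align*}
Integration gives the convergence of $R-t$ and \eqref{freeze}. For $K=\frac13$, condition \eqref{range} reads $b>1-\frac{\sqrt3}{2}$, so $a>\frac12$.
\end{proof}

\appendix

\section{Solution of the Rankine--Hugoniot conditions}\label{app:RH}

\begin{proof}[Proof of Lemma \ref{lem:RH}]
Write $V=\tanh\psi$. The spacetime unit normal of the shock is $\mathsf{N}=\sinh\psi\,\partial_t+\cosh\psi\,\nu_s\cdot\partial_x$. The jump conditions are
\begin{align*}
-n\,g(u,\mathsf{N})=n_0\sinh\psi=:\mathsf{j},\qquad hu-h_0\partial_t=\frac{p-\eta}{\mathsf{j}}\,\mathsf{N}.
\end{align*}
For an outgoing compressive shock, $\mathsf{j}>0$ and $p>\eta$. Hence $\nu=\nu_s$.

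Put $\beta=\tanh(\psi-\theta)$, $\gamma=\cosh\theta$, $y=\beta\sinh\theta$ and $\varrho=n_0/n$. The mass condition, and the components of the second condition along $m$ and $u$, read
\begin{align*}
\varrho=\frac{\beta}{\sinh\theta+\beta\gamma},\qquad p-\eta=nh_0y,\qquad h=h_0(\gamma+y).
\end{align*}
Inserting these into the equation of state gives
\begin{align}\label{hug}
y=K\big(\gamma-1+\varsigma(1-\varrho)\big),\qquad c^2=K\Big(1-\frac{1-\varsigma}{\gamma+y}\Big).
\end{align}
Divide the first relation by $\sinh\theta$. The implicit function theorem then determines $\beta$ as a smooth function of $(e^{-\theta},\varsigma)$, equal to $K$ when $e^{-\theta}=0$. This proves \eqref{RH} and the smoothness claims.

Denote $\gamma$-derivatives at fixed $\varsigma$ by a subscript. We have
\begin{align*}
\cosh\psi=(\gamma+y)\cosh(\psi-\theta),\qquad \partial_\theta\psi=1+\frac{\partial_\theta\beta}{1-\beta^2},\qquad \partial_\theta\beta=y_\gamma-\frac{\beta\gamma}{\sinh\theta}.
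\end{align*}
Therefore
\begin{align*}
\alpha\beta=\frac{y\,(1-\beta^2+\partial_\theta\beta)}{\gamma+y}=\frac{y(1+y_\gamma)}{\gamma+y}-\beta^2 .
\end{align*}
Using \eqref{hug} and $y_\gamma=K(1-\varsigma\varrho_\gamma)$, we find
\begin{align*}
(1-\mu)(c^2-\beta^2)(\gamma+y)=K(\gamma+y-1+\varsigma)-y-yy_\gamma=K\varsigma\,(\varrho+y\varrho_\gamma).
\end{align*}
The function $\gamma\varrho$ is smooth and positive in $(\gamma^{-1},\varsigma)$. Hence $\varrho+y\varrho_\gamma=\varrho\,(1-K+O(\gamma^{-1}))>0$. Also $c^2-\beta^2$ is close to $K-K^2>0$. This proves the claims about $\mu$.
\end{proof}

\section{Compatible data and local existence for a warm ambient gas}\label{app:local}

\begin{lemma}\label{lem:data}
Let $\delta_0$ be small, and let $R(1,\cdot)-1$ and $\Theta_s|_{t=1}$ be any functions that are sufficiently small in $C^\infty(\bS)$. Then there are compatible data with these values that satisfy \eqref{small}. Moreover, any compatible data satisfying \eqref{small} with $\eta=0$ are the smooth limit, as $\eta\downarrow0$, of compatible data with ambient pressure $\eta$.
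\end{lemma}
\begin{proof}
Since $|\nu|=1$, we parametrize $w$ by its component orthogonal to $\nu_s$. Prescribe $R(1,\cdot)$ and a formal Taylor series in $\tau$ for $\Theta_s$. The equation $\partial_tR=V/(\nu_s\cdot\omega)$ determines the series of $R$. The jump conditions determine the series of the remaining unknowns on $z=0$. The equations \eqref{red}, solved for the $z$-derivatives, then determine the full series in $(\tau,z)$. Data are compatible exactly when their Taylor series at $z=0$ arises in this way.

Each coefficient is a smooth function of $(\delta_0,\eta)$ and of finitely many derivatives of $R(1,\cdot)-1$ and $\Theta_s$. It equals the corresponding coefficient of $\widetilde U$ when all of these vanish. Borel's lemma gives the first claim. For the second, keep $R(1,\cdot)$ and the series of $\Theta_s$ fixed. Apply Borel's lemma, with parameter $\eta$, to the change in the Taylor series of the data.
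\end{proof}

We use the following result of Majda \cite{Ma1} and M\'etivier \cite[Section 4]{Me}. The persistence of smoothness is the continuation principle of \cite{Me}. That reference treats fronts that are graphs, and it applies to compact fronts in local charts, by finite speed of propagation.

\begin{theorem}[Majda, M\'etivier]\label{thm:MM}
Consider a symmetrizable hyperbolic system of conservation laws in three space dimensions, with characteristic speeds of constant multiplicity. Let the data be smooth up to a smooth compact surface from either side, constant outside a compact set, and compatible to all orders. Suppose that they define a uniformly stable Lax shock at each point of the surface. Then for a short time there is a solution with a single smooth front, smooth up to the front from either side. For a fixed integer $s_0$, this time is bounded below in terms of the $C^{s_0}$ bounds of the data and of the embedded surface, and of compact sets containing the states and the uniformly stable shocks that occur in the data.
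\end{theorem}

For $n,p>0$, the system \eqref{euler} is symmetrizable, with speeds of multiplicities $1,3,1$. It remains to check the condition on the shock. The next lemma is a case of Kontorovich's criterion \cite{Ko}, and we include the short proof.

\begin{lemma}\label{lem:UKL}
For large $\theta$ and small $\varsigma>0$, the shock \eqref{RH} is a uniformly stable Lax shock.
\end{lemma}
\begin{proof}
The front is supersonic relative to the gas ahead, and $0<\beta<c$ behind it. So it is a Lax shock, and there are no stable modes ahead of it.

Linearize at a planar shock between constant states, and let $\varphi$ be the displacement of the front. By \eqref{RH}, on the front the variations of $P$ and $S$ are multiples of the variation of $\theta$. The variations of $\theta$ and $\nu_A$ are nonzero multiples of $D\varphi$ and $Y_A\varphi$, respectively. All relations in the proof of Lemma \ref{lem:shock} hold exactly.

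Consider a mode on which $D$ and $Y_A$ act as multiplication by $\hat D$ and $i\hat Y_A$, with $\operatorname{Re}\hat D\ge0$, $\hat Y$ real and $(\hat D,\hat Y)\ne0$. We must show that the mode vanishes if it satisfies the jump conditions and lies in the stable subspace, extended continuously to $\operatorname{Re}\hat D=0$.

The pressure of such a mode solves the wave equation, and $M$ acts on it as multiplication by
\begin{align*}
\hat M=c^{-1}\big(\hat D^2+(c^2-\beta^2)|\hat Y|^2\big)^{1/2}.
\end{align*}
The branch is the one with $\operatorname{Re}\hat M>0$ for $\operatorname{Re}\hat D>0$. Indeed, for $\hat Y=0$ this branch gives the sound wave that leaves the shock. The numbers $\hat M$ and $\hat D$ lie in the same closed quadrant and are not both zero. Since $\sigma_1,\sigma_2>0$, we get $(\hat M+\sigma_1\hat D)(\hat M+\sigma_2\hat D)\ne0$. By \eqref{bc}, the pressure of the mode vanishes.

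The other components are then constant along $X_0$, which is transversal to the front. The variations of $\theta$ and $S$ vanish on the front, hence everywhere. This gives $\hat D\varphi=0$. The first equation in \eqref{frameeq} gives $|\hat Y|^2\varphi=0$. So $\varphi=0$, and the variation of $\nu$ vanishes as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} P. Best and R. Sari, \textit{Second-type self-similar solutions to the ultrarelativistic strong explosion problem}, Phys. Fluids {\bf 12} (2000), 3029.

\bibitem{BM} R. D. Blandford and C. F. McKee, \textit{Fluid dynamics of relativistic blast waves}, Phys. Fluids {\bf 19} (1976), 1130.

\bibitem{BT} A. Blokhin and Yu. Trakhinin, \textit{Stability of strong discontinuities in fluids and MHD}, Handbook of Mathematical Fluid Dynamics, Vol. I, North-Holland, 2002, 545--652.

\bibitem{Co} J.-F. Coulombel, \textit{Weakly stable multidimensional shocks}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 21} (2004), 401--443.

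\bibitem{FMO} G. Fournodavlos, E. Marshall and T. A. Oliynyk, \textit{Future stability of perfect fluids with extreme tilt and linear equation of state $p=c_s^2\rho$ for the Einstein-Euler system with positive cosmological constant: The range $\frac13<c_s^2<\frac37$}, arXiv:2404.06789.

\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, \textit{Stable Big Bang formation for Einstein's equations: The complete sub-critical regime}, J. Amer. Math. Soc. {\bf 36} (2023), 827--916.

\bibitem{GR} D. Ginsberg and I. Rodnianski, \textit{The stability of irrotational shocks and the Landau law of decay}, arXiv:2403.13568.

\bibitem{Gr} A. Gruzinov, \textit{Ultra-relativistic blast wave: Stability and strong non-universality}, arXiv:astro-ph/0012364.

\bibitem{HJ} T. Ha-Duong and P. Joly, \textit{On the stability analysis of boundary conditions for the wave equation by energy methods. Part I: The homogeneous case}, Math. Comp. {\bf 62} (1994), 539--563.

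\bibitem{JM} M. H. Johnson and C. F. McKee, \textit{Relativistic hydrodynamics in one dimension}, Phys. Rev. D {\bf 3} (1971), 858.

\bibitem{Ko} V. M. Kontorovich, \textit{Stability of shock waves in relativistic hydrodynamics}, Sov. Phys. JETP {\bf 7} (1958), 127.

\bibitem{LWY} J. Li, I. Witt and H. Yin, \textit{Global multidimensional shock waves for 2-D and 3-D unsteady potential flow equations}, arXiv:1310.3470.

\bibitem{Li} H. Lindblad, \textit{Well posedness for the motion of a compressible liquid with free surface boundary}, Comm. Math. Phys. {\bf 260} (2005), 319--392.

\bibitem{Ma1} A. Majda, \textit{The existence of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. {\bf 43} (1983), no. 281.

\bibitem{Ma2} A. Majda, \textit{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \textit{On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. {\bf 196} (2022), 779--889.

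\bibitem{Me} G. M\'etivier, \textit{Stability of multidimensional shocks}, Advances in the Theory of Shock Waves, Birkh\"auser, 2001, 25--103.

\bibitem{Sa} R. Sari, \textit{First and second-type self-similar solutions of implosions and explosions containing ultra-relativistic shocks}, arXiv:astro-ph/0505174.

\bibitem{WLW} X. Wang, A. Loeb and E. Waxman, \textit{Stability of an ultra-relativistic blast wave in an external medium with a steep power-law density profile}, arXiv:astro-ph/0212519.

\end{thebibliography}
\end{document}
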